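# Automorphy of symmetric and exterior powers of GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\mathrm{GL}_n$ over a CM field, with $n\ge 3$ and with monodromy group containing $\mathrm{SL}_n$. We prove that for every $k$ the symmetric power $\mathrm{Sym}^k\pi$ and the exterior power $\Lambda^k\pi$ are automorphic and cuspidal, provided that their Hodge–Tate weights are distinct.

> *Un minimum bien employé suffit à tout.*
>
> "Le Tour du monde en quatre-vingts jours", Jules Verne

## 1. Introduction

The starting point of this paper is [14], where Dieulefait proves the automorphy of regular $m$-fold tensor products of level 1 cuspforms. He joins one factor to a CM form by a "safe chain" of congruences, along which automorphy lifting theorems carry the desired functoriality. The chain is built by hand and ends with computations in small spaces of classical modular forms. Dieulefait and Pacetti [15] later proposed to obtain such chains from the connectedness of Hecke algebras, in the spirit of Mazur's theorem [26], as a general path to Langlands functoriality.

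Our goal is to carry this out for $\mathrm{GL}_n$ and to apply it to symmetric and exterior powers. For Hilbert modular forms all symmetric powers are automorphic, by Newton and Thorne [30], [31], [32]. In higher rank, Kim [22] constructed the exterior square of $\mathrm{GL}_4$, and Arias-de-Reyna and Dieulefait [1] treated certain products $\mathrm{GL}_2\otimes\mathrm{GL}_n$. As far as we know, a general regular symmetric or exterior power was only known to be automorphic potentially, that is, over an unspecified extension [4].

There are two obstacles.

- No explicit chain is available in higher rank. An abstract chain would pass through primes at which we control neither the residual images nor the components of the local deformation rings.
- A CM form is a poor base case, because its symmetric powers are reducible.

We get around the first obstacle without exhibiting a chain. In a suitable space of forms on a definite unitary group, consider the orthogonal projector onto the forms whose lift exists. A lifting theorem valid at every prime shows that its denominators stay bounded as the level grows (Sections 2 to 4). Its matrix is therefore sparse. We then prove that a sparse projector commuting with the Hecke operators must be trivial (Section 5). Hence either all forms have a lift or none has. The lifting theorem adapts the method of [31], and the auxiliary places that force large residual images descend from the good-dihedral primes of [21], also used in [14].

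It remains to find one form with large monodromy whose lift exists. We find it on an eigenvariety, close to a sum of Hecke characters with a critical refinement (Sections 6 and 7). The use of such points goes back to Bellaïche and Chenevier [5], and eigenvarieties were applied to functoriality in [30]. The new feature is that we choose different critical refinements at many $p$-adic places, so that a singular deformation space becomes irreducible. The Selmer groups that intervene are killed by twisting, as in Mazur and Rubin [27].

Our main result is the following.

**Theorem 1.1.** *Let $F$ be a CM field, let $n\ge3$, and let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$. Suppose that the Zariski closure of the image of one of its Galois representations $\rho_\pi$ contains $\mathrm{SL}_n$. Let $r:\mathrm{GL}_n\to\mathrm{GL}_N$ be an irreducible algebraic representation, for instance $\mathrm{Sym}^k$ or $\Lambda^k$. Suppose that $r\circ\rho_\pi$ has $N$ distinct Hodge–Tate weights at every embedding of $F$.*

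*Then there is a cuspidal automorphic representation $r(\pi)$ of $\mathrm{GL}_N(\mathbb A_F)$ such that $\mathrm{rec}(r(\pi)_v)=r\circ\mathrm{rec}(\pi_v)$ at every place $v$. In particular, if $N>1$, then $L(s,\pi,r)$ is entire and satisfies the expected functional equation.*

**Remarks.** There is no restriction on the level of $\pi$ or on the field $F$. For a given $r=\mathrm{Sym}^k$ or $\Lambda^k$, regularity excludes only the weights lying on finitely many hyperplanes. On the other hand, a given $\pi$ has only finitely many regular symmetric powers, and we say nothing about the irregular ones.

The monodromy condition plays the role of "non-CM". For $\mathrm{Sym}^k$ with $k\geq2$ and for $\Lambda^k$ with $2\le k\le n-2$, it is automatic when $\pi$ is a twist of Steinberg at some place. Indeed, the other irreducible connected groups containing a regular unipotent element are essentially self-dual, and this is incompatible with regularity.

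In Section 7 we use once the multiplicity formula for unitary groups [28], [20], for a sum of Hecke characters. The results on which that formula was conditional are supplied by the recent preprints [2] and [18].

## 2. In which a lifting theorem valid at every prime is proved

Fix $n\ge3$ and an irreducible $r$ of dimension $N>1$. Regularity forces the weights of $r$ to have multiplicity one, so we assume this.

A *form* is a regular algebraic, conjugate self-dual, cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$. We write $\rho_\pi$ for its $\ell$-adic representation, for a choice of $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$. We say that:

- $\pi$ is *$r$-regular* if $r\circ\rho_\pi$ has distinct Hodge–Tate weights;
- $\pi$ has *large monodromy* if the Zariski closure of the image of $\rho_\pi$ contains $\mathrm{SL}_n$;
- $\pi$ is *liftable* if $r\circ\rho_\pi$ is attached to a regular algebraic cuspidal representation.

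Large monodromy is independent of $\iota$, because the semisimple rank of the monodromy group is [19, Theorem 3.19, Remark 3.22]. Liftability is independent of $\iota$, and it is invariant under twists and under $\mathrm{Aut}(\mathbb C)$. A fixed twist turns the polarization of $r\circ\rho_\pi$ into the standard one. We suppress this twist from the notation.

*Base change* always means restriction to a solvable CM extension. For forms with large monodromy it does not affect liftability [4, Lemma 2.2.2]. It can realize given finite extensions at finitely many places. It also lets us assume that $F/F^+$ is unramified at all finite places and that $4\mid[F^+:\mathbb Q]$. We then pass freely between general linear groups and definite unitary groups that are quasi-split at all finite places [23].

**Definition.** A representation $\bar\rho:G_F\to\mathrm{GL}_n(\overline{\mathbb F}_\ell)$ is *big* if the last term $H$ of the derived series of its image is conjugate to $\mathrm{SL}_n(k)$ or $\mathrm{SU}_n(k)$, with $|k|\ge q_0$.

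We choose $q_0=q_0(n,r)$ so large that the following hold.

(B1) $H^0(H,\mathfrak{pgl}_n)=H^1(H,\mathfrak{pgl}_n)=0$.

(B2) There is $g\in H$ such that $g$ and $r(g)$ have distinct eigenvalues. Every nonzero submodule of $\mathfrak{pgl}_n$ has nonzero image in the $g$-coinvariants.

For (B1), the Schur multiplier of $H$ has no $\ell$-part, and the standard representation has no self-extensions. The latter holds by [17] for large $\ell$, and by generic cohomology [11], [3] for the remaining $\ell$. For (B2), the socle of $\mathfrak{pgl}_n$ is the image of $\mathfrak{sl}_n$, whose zero weight space is nonzero because $n\ge3$.

Bigness is preserved by base change. If $\bar\rho_\pi$ is big and $\ell\nmid n$, then $\pi$ has large monodromy, since the Lie algebra of the projective image is a nonzero submodule of the irreducible module $\mathfrak{pgl}_n$.

Two representations of an $\ell$-adic local Galois group are *potentially connected* if, over some finite extension, they are crystalline and lie on the same geometric irreducible component of a crystalline lifting ring. This does not depend on the choice of lattices (see the proof of [4, Lemma 1.4.1]).

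**Theorem 2.1.** *Let $\ell$ be any prime. Let $\pi,\pi'$ be $r$-regular forms with large monodromy and the same central character, and put $\rho=\rho_\pi$, $\rho'=\rho_{\pi'}$. Suppose that:*

1. *$\bar\rho\cong\bar\rho'$ is big;*
2. *$\rho$ and $\rho'$ are potentially unramified away from $\ell$;*
3. *$\rho$ and $\rho'$ are potentially connected at each place above $\ell$.*

*If $\pi$ is liftable, then so is $\pi'$.*

Nothing is assumed about $r\circ\bar\rho$, which is usually reducible for small $\ell$.

*Proof.* **Step 1: local families.** After base change, both representations are unramified outside $\ell$, and the places above $\ell$ are split over $F^+$. Let $S$ be the set of places of $F^+$ above $\ell\infty$. Extend $\rho$ and $\rho'$ to homomorphisms $G_{F^+}\to\mathcal G_n(\mathcal O)$ as in [12].

We conjugate $\rho'$ and rescale its invariant pairing, enlarging $\mathcal O$ to extract an $n$-th root. The two homomorphisms then have the same reduction, the same multiplier, and the same composite with $\det:\mathcal G_n\to\mathcal G_1$. In this proof a *lift* is a lift with this multiplier and this determinant. Lifts are governed by $\mathfrak{sl}_n$, whose Cartier dual is $W=\mathfrak{pgl}_n(1)$.

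For each $v\in S$ there is a lift of $\bar\rho|_{G_v}$ over a flat, geometrically integral, complete local $\mathcal O$-algebra $A_v$ that specializes to $\rho|_{G_v}$ and to $\rho'|_{G_v}$.

- If $v\mid\ell$, take the crystalline component through both points. Its determinant is wrong by an unramified character. We extract an $n$-th root of that character over a finite cover, and untwist. The two points are then changed by unramified characters of order dividing $n$, which a further base change removes.
- If $v$ is real, a lift is a symmetric matrix with a given determinant. This hypersurface is flat with smooth generic fibre. Its special fibre is smooth, except along the alternating matrices when $\ell=2$, and these have codimension $n$. So it is normal over every $\mathcal O$, and we take its completed local ring.

Put $A=(\widehat\bigotimes_vA_v)[[y]]$, which is a domain. Let $x,x':A\to\mathcal O$ be the points given by $\rho$ and $\rho'$, with $x(y)=0$ and $x'(y)=\varpi$. Then $A$ surjects onto the fibre product of two copies of $\mathcal O$ over the residue field.

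**Step 2: global families.** We claim that there is an integer $q$ with the following property. For each $j$ there are a set $Q_j$ of $q$ places of $F^+$, split in $F$, and a lift $\rho_j$ over $A/\mathfrak m_A^j$, unramified outside $S\cup Q_j$, such that:

(a) for $v\in Q_j$, we have $\mathrm Nv\equiv1\pmod{\ell^j}$, and both $\bar\rho(\mathrm{Frob}_v)$ and $r(\bar\rho(\mathrm{Frob}_v))$ have distinct eigenvalues;

(b) for $v\in S$, the restriction $\rho_j|_{G_v}$ is conjugate to the family of Step 1;

(c) modulo $\varpi^j$, the lift $\rho_j$ specializes to $\rho$ at $x$ and to $\rho'$ at $x'$.

Choose $j'\ge j$ such that $\ell^{j'}$ kills the principal units of $A/\mathfrak m_A^j$. By (B1), a nonzero class in $H^1(G_{F^+,S},W)$ stays nonzero over the field cut out by $\bar\rho$ and $\zeta_{\ell^{j'}}$. By (B2) and Chebotarev's theorem, it is then nonzero at some place $v$ as in (a) with $\mathrm Nv\equiv1\pmod{\ell^{j'}}$. So, with $q=\dim H^1(G_{F^+,S},W)$, we can choose $Q_j$ such that no nonzero class in $H^1(G_{F^+,S\cup Q_j},W)$ is trivial at all places of $Q_j$.

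Poitou–Tate duality now gives two statements for $\mathfrak{sl}_n$ and the group $G_{F^+,S\cup Q_j}$. First, a class in $H^2$ that is locally trivial vanishes. Second, $H^1$ surjects onto $\bigoplus_{v\in S}H^1(G_v,\mathfrak{sl}_n)$.

Start with the pair $(\rho,\rho')$, and lift it through successive small extensions up to $A/\mathfrak m_A^j$. There is no local obstruction at $S$, by Step 1. There is none at $Q_j$, where lifts are sums of characters, by the choice of $j'$. So there is no global obstruction, and the surjectivity lets us impose (b) at each stage. This proves the claim.

**Step 3: patching in rank $N$.** Consider $\mathcal O$-valued forms on the definite unitary group in $N$ variables, with the weight of $r(\pi)$ and a fixed sufficiently small level at an auxiliary place. Localize at $r\circ\bar\rho$. Call this module $M_\emptyset$, and its Hecke algebra $\mathbb T_\emptyset$.

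Let $\Delta_j$ be the $\ell$-part of $\prod_{v\in Q_j}(k_v^\times)^N$. Let $M_j$ be the corresponding module with Taylor–Wiles level at $Q_j$, localized at an ordering of the Frobenius eigenvalues. It is free over $\mathcal O[\Delta_j]$. By (a), its coinvariants have the same rank and the same systems of eigenvalues as $M_\emptyset$. Let $\mathbb T_j$ be its Hecke algebra.

Let $P_j$ be the ring of conjugate self-dual pseudodeformations of $r\circ\bar\rho$ that are semistable at $\ell$ with weights in a fixed interval, and unramified outside $S$, $Q_j$ and the auxiliary place. We use three results of [29, Section 2 and Theorem A].

- The rings $P_j$ have a bounded number of topological generators.
- The tangent space of $P_j$ at $r\circ\rho$, with coefficients in $\mathcal O/\varpi^m$, agrees with the corresponding adjoint Selmer group, up to a power of $\ell$ independent of $j$ and $m$.
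- Without $Q_j$, these Selmer groups have bounded exponent. This is the vanishing of $H^1_f(F^+,\mathrm{ad}(r\circ\rho))$. It applies because $\pi$ is liftable and large monodromy makes the image of $r\circ\rho$ enormous.

Let $C_j$ be the image of $P_j$ in $\mathbb T_j\times A/\mathfrak m_A^j$, where the second map is given by $r\circ\rho_j$. At $v\in Q_j$, the pseudorepresentation is a sum of $N$ residually distinct characters. They take values in $C_j$, by Hensel's lemma and a Vandermonde determinant. Their restrictions to inertia make $C_j$ an $\mathcal O[\Delta_j]$-algebra, compatibly with the diamond operators.

Let $\mathfrak a$ be the augmentation ideal. A Selmer class along which these characters stay unramified is itself unramified at $Q_j$. Hence the cotangent space of $C_j/\mathfrak a$ at $r\circ\rho$ is killed by a power of $\ell$ independent of $j$.

Patching gives a complete Noetherian local algebra $C_\infty$ over $S_\infty=\mathcal O[[y_1,\dots,y_{Nq}]]$, a homomorphism $C_\infty\to A$, and a $C_\infty$-module $M_\infty$ that is finite free over $S_\infty$. The point $x$ lies in the support of $M_\infty$, and $C_\infty$ acts on $M_\infty/\mathfrak a$ through $\mathbb T_\emptyset$.

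By the cotangent bound, the completion of $C_\infty[1/\ell]$ at $x$ is a quotient of the completion of $S_\infty[1/\ell]$ at $\mathfrak a$. The latter acts freely on the completion of $M_\infty$ at $x$, so the two rings are equal. Therefore the annihilator of $M_\infty$ is killed by an element $f\in C_\infty$ with $x(f)\neq0$. Since $A$ is a domain, this annihilator maps to zero in $A$.

It follows that $x'$ lies in the support of $M_\infty$. As $x'$ kills $\mathfrak a$, it factors through $\mathbb T_\emptyset$. Thus $r\circ\rho'$ is automorphic, and the automorphic representation is cuspidal because $r\circ\rho'$ is irreducible. ∎

## 3. In which two forms are moved into a space where every residual image is big

This section and the next two prove the following connectedness theorem.

**Theorem 3.1.** *Let $\pi$ and $\pi^0$ be $r$-regular forms over $F$, with large monodromy and the same central character. If one of them is liftable, then so is the other.*

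Suppose that $\pi$ is liftable and $\pi^0$ is not. We shall replace both forms several times, using the next lemma.

**Lemma 3.2.** *Let $t$ be a prime, large in terms of $r$, with $\zeta_t\notin F$. Let $\pi$ be an $r$-regular form whose $t$-adic representation is residually big and potentially diagonalizable above $t$. Let $S$ be a finite set of places split over $F^+$, containing the places above $t$ and the ramified places of $\pi$.*

*At one place $u$ of each conjugate pair in $S$, choose a lift of $\bar\rho_\pi|_{G_u}$ whose determinant is an unramified twist of $\det\rho_\pi$. Require it to be potentially diagonalizable and $r$-regular if $u\mid t$.*

*Then there is a form $\pi_1$, unramified outside $S$, whose local representations connect to these lifts. It has large monodromy and the central character of $\pi$, and it is liftable if and only if $\pi$ is.*

*Proof.* Existence is [4, Theorem 4.4.1]. The determinants differ by an unramified character of $t$-power order, and we twist by its $n$-th root. The representation $r\circ\bar\rho_\pi$ is irreducible on $G_{F(\zeta_t)}$, and $r$ preserves potential diagonalizability. So [4, Theorem 4.2.1] applies in both directions. ∎

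Away from $t$ we always choose generic local lifts without monodromy. Then $\pi_1$ has the same inertial types, again without monodromy [4, Lemma 1.3.4].

By Larsen's theorem [24] (see also [4, §5.2]), both residual images contain $\mathrm{SL}_n(\mathbb F_t)$ for all primes $t$ that split completely in a suitable number field, apart from a set of density zero. For large $t$ the representations are also Fontaine–Laffaille, hence potentially diagonalizable.

**First move: level and weight.** Take such a prime $t_0$. After base change, both residual representations are trivial at all ramified places and above $t_0$, and the common determinant is unramified away from $t_0$.

We choose unramified lifts away from $t_0$ and sums of crystalline characters above $t_0$, the same for both forms. So we may assume that $\pi$ and $\pi^0$ are everywhere unramified, of the same $r$-regular weight $\lambda$.

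We take $\lambda$ generic in the following sense. The corresponding representation $V$ of $\mathrm U(n)^{[F^+:\mathbb Q]}$ is nontrivial on each factor $\mathrm{SU}(n)$, and no outer automorphism of $\mathrm{PU}(n)^{[F^+:\mathbb Q]}$ preserves it as a projective representation.

From now on $F$ is fixed. Let the Hodge–Tate weights lie in an interval of length $h$. Let $\Sigma_0$ be the set of primes that ramify in $F$ or are at most $n(h+1)+1$. Let $F_1$ be the compositum of the finitely many extensions of $F$ of degree at most $n$ that are unramified outside $\Sigma_0$.

**Second and third moves: four auxiliary places.** Take a large prime $t_1>q_0+1$ as above, split in $F$, and congruent to $1$ modulo $n\cdot(n^2[F_1:\mathbb Q])!$.

Let $F_2/F_1$ be the smallest extension over which both projective images equal $\mathrm{PSL}_n(\mathbb F_{t_1})$. It has degree at most $n^2$, so $n$ divides $[F_2(\zeta_{t_1}):F_2]$. The joint image of $G_{F_2}$ is either the product of the two simple groups or the graph of an automorphism. Automorphisms preserve the elements whose eigenvalues are proportional to the $n$ distinct $n$-th roots of unity.

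Chebotarev's theorem therefore gives a place $u_1$ of degree one, split completely in $F_1$, such that $\mathrm Nu_1$ has order $n$ modulo $t_1$ and both residual Frobenius elements are of this kind. At $u_1$, both residual representations lift to a representation induced from the unramified extension of degree $n$, by a character whose restriction to inertia has order $t_1$. We call $u_1$ a *supercuspidal place*.

Choose also a place $u_1'$ of degree one with $\mathrm Nu_1'\equiv1\pmod{t_1}$, at which both residual representations are trivial. There we lift to the inertial type $\vartheta^{n-1}\oplus(\vartheta^{-1})^{\oplus(n-1)}$, where $\vartheta$ has order $t_1$. We call $u_1'$ a *reflection place*.

We take the two residue characteristics distinct and larger than $nt_1h+1$ and than all primes of $\Sigma_0$, and we apply Lemma 3.2. Then we repeat the construction with a much larger prime $t_2$ and new places $u_2,u_2'$, keeping the types at $u_1,u_1'$. Put $\Sigma=\{u_1,u_1',u_2,u_2'\}$. We identify a split place of $F^+$ with a chosen place of $F$ above it.

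**Lemma 3.3.** *Let $\pi$ be a form of weight $\lambda$ with these types at $\Sigma$. Suppose that it is unramified elsewhere, except perhaps at one more place of degree one and new residue characteristic $p\notin\Sigma_0$. At that place, suppose that it has no monodromy and a tame type of order $e$ prime to $n!$, with $p>neh+1$. Then $\bar\rho_\pi$ is big for every $\ell$ and every $\iota$.*

*Proof.* Choose $i\in\{1,2\}$ such that $\ell$ is different from $t_i$ and from the residue characteristics of $u_i$ and $u_i'$. Then $\bar\rho_\pi|_{G_{u_i}}$ is irreducible.

Suppose that $\bar\rho_\pi$ is induced from a proper extension $K/F$, necessarily of degree at most $n$. Away from $\ell$, inertia has image of order prime to $n!$, so $K$ is unramified there.

We claim that $K$ is also unramified above $\ell$ if $\ell\notin\Sigma_0$. The representation $\rho_\pi$ becomes crystalline over a local field $L$ whose ramification degree $e$ is prime to $n!$ and satisfies $neh<\ell-1$. If $K$ were ramified, two of the characters of $I_L$ occurring in $\bar\rho_\pi$ would have a ratio of order $m$, with $1<m\le n$.

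By [9], the tame inertia weights lie in an interval of length $eh$. So this ratio is a product of fundamental characters with exponents of absolute value at most $eh$. The exponents of its $m$-th power have absolute value less than $\ell-1$, and that power is trivial. Hence all the exponents vanish, a contradiction.

Thus $K\subset F_1$. Then $u_i$ splits completely in $K$, which contradicts the irreducibility at $u_i$. So the image is primitive.

Inertia at $u_i'$ gives a homology of prime order $t_i>n$ in the projective image. The normal subgroup generated by its conjugates is irreducible, by Clifford's theorem. It is also primitive, since such a homology fixes every block of a system of imprimitivity. By Wagner's theorem [34], it lies between $\mathrm{PSL}_n(k)$ and $\mathrm{PGL}_n(k)$, or between $\mathrm{PSU}_n(k)$ and $\mathrm{PGU}_n(k)$. Finally $|k|\ge t_i-1$. ∎

**Last move: a place that goes to infinity.** We need the following result of Le, Le Hung, Levin and Morra [25, Theorem 7.3.2]. For each regular Hodge–Tate type there is a nonzero polynomial $P\in\mathbb Z[X_1,\dots,X_n]$, independent of $p$, with the following property. Let $\bigoplus_i\tilde\omega^{m_i}$ be a tame type for $\mathbb Q_p$, with $\tilde\omega$ the Teichmüller character and $(m_i)$ in the lowest alcove, and suppose that $P(m)\not\equiv0\pmod p$. Then, for every semisimple representation over a finite field $\mathbb F$, the potentially crystalline lifting ring over $W(\mathbb F)$ of this type is zero or a domain.

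Let $P$ be the product of these polynomials over the Hodge–Tate types occurring in $\lambda$. Fix a prime $t_3$, split in $F$ and larger than all those used so far. Fix integers $a_1\gg a_2\gg\dots\gg a_n\gg0$.

Let $v$ range over the places whose residue characteristic $p$ is large and splits completely in $F(\zeta_{t_3^{a_1}})$ and in the fields cut out by our two representations modulo $t_3$. Choose characters $\theta_i'$ of $k_v^\times$ of orders $t_3^{a_i}$.

For any Galois conjugate of $\theta'$ we have $m_i=(p-1)b_i\equiv-b_i\pmod p$, where, up to order, $b_i\in(0,1)$ has denominator $t_3^{a_i}$. One monomial of $P(-b)$ has smaller $t_3$-adic valuation than all the others. So $P(-b)\ne0$, and $P(m)\not\equiv0\pmod p$ for large $p$. Let $\theta$ be the twist of $\theta'$, of $t_3$-power order, with $\prod_i\theta_i=1$. Twisting does not change the lifting rings.

Let $\mathcal P_v$ be the set of forms of weight $\lambda$, with our central character $\omega$, with the chosen types at $\Sigma$ and type $\theta$ at $v$, without monodromy, and unramified elsewhere. By Lemma 3.2, **each $\mathcal P_v$ contains a liftable form and a form that is not liftable.** By Lemma 3.3, all members of $\mathcal P_v$ are residually big at all primes, and so they have large monodromy.

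## 4. In which congruences bound the denominators of a projector

Let $G$ be the definite unitary group in $n$ variables over $F^+$, let $\bar G$ be its adjoint group, and let $G^1$ be its derived group. Let $U$ be the level that is hyperspecial outside $\Sigma$ and equal to the first principal congruence subgroup at $\Sigma$. It is neat, also in $\bar G$. Put
$$\mathcal G=\bar G(F^+)\,G(\mathbb A^\infty)\subset\bar G(\mathbb A^\infty),\qquad X=\bar G(F^+)\backslash\mathcal G/U .$$
By Hasse's norm theorem, $X$ is the usual class set of $G$ modulo the centre. Fix representatives for its points.

Let $I_v$ be the principal series representation of $\mathrm{GL}_n(k_v)$ attached to $\theta$. It has a monomial basis indexed by the set $\mathcal F_v$ of flags over $k_v$. Let $M_v$ be the space of automorphic forms on $G$ of weight $V$, central character $\omega$ and level $U$ away from $v$, transforming by $\theta$ under the Iwahori subgroup at $v$. We view its elements in two ways: as functions $X\to V\otimes I_v$, and as functions from $Y=X\times\mathcal F_v$ to $V$.

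At $u\in\Sigma$, let $\tau_u$ be the representation of $\mathrm{GL}_n(k_u)$ that detects our inertial type without monodromy. It is cuspidal at a supercuspidal place. At a reflection place it is induced from a character of $\mathrm{GL}_1\times\mathrm{GL}_{n-1}$. Let $e_\tau$ be the projector onto the $\bigotimes_u\tau_u$-isotypic part.

The systems of Hecke eigenvalues in $e_\tau M_v$ are those of $\mathcal P_v$. Write
$$e_\tau=e_v+e_v^0,$$
where $e_v$ and $e_v^0$ are the nonzero orthogonal projectors onto the liftable and the non-liftable eigenspaces. They are matrices indexed by $Y\times Y$, with entries in $\mathrm{End}(V)$.

**Proposition 4.1.** *The entries of $e_v$ and $e_v^0$ lie in a finite set that does not depend on $v$.*

*Proof.* All our data are defined over a CM number field $K$ independent of $v$. The space $M_v$ has the usual $\mathcal O_K$-lattice, which is a direct sum over $(x,b)\in Y$ of lattices in $V$ depending only on $x$.

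Liftability is invariant under $\mathrm{Aut}(\mathbb C)$, so $e_v$ is defined over $K$. Each Galois conjugate of $e_v$ is an orthogonal projector on the conjugate space, because the Hecke operators are normal. So the entries are bounded at every archimedean place. It remains to bound their denominators.

Fix a place of $K$ above a prime $\ell$. Let $\mathbb T$ be the integral $\ell$-adic Hecke algebra of $e_\tau M_v$, generated at the good split places prime to $\ell$. Then $e_v$ is an idempotent of $\mathbb T[1/\ell]$. The denominators of $e_\tau$ are fixed, so it suffices to find $c_\ell$ with $\ell^{c_\ell}e_v\in\mathbb T$, independent of $v$ and zero for almost all $\ell$.

We work in a local factor $\mathbb T_{\mathfrak m}$. By Theorem 2.1, two of its points that are potentially connected above $\ell$ are both liftable or both not. There are three cases.

*The prime $\ell$ is not in $\Sigma_0$ and does not lie below $\Sigma\cup\{v\}$.* The Fontaine–Laffaille lifting rings are formally smooth [12, §2.4]. So $e_v$ is $0$ or $1$ on $\mathbb T_{\mathfrak m}$.

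*The prime $\ell$ is the residue characteristic $p$ of $v$.* We may assume that $p$ is unramified in $K$. Given two points of $\mathbb T_{\mathfrak m}$, choose lattices at $v$ with semisimple reduction. Both then lie on the spectrum of a domain over $W(\mathbb F)$, for a large finite field $\mathbb F$. After conjugating one of them over $W(\mathbb F)$, which does not affect liftability, they lie on the same geometric component. The other places above $p$ are Fontaine–Laffaille. So again $e_v$ is $0$ or $1$.

*The prime $\ell$ is one of the finitely many others.* By residual irreducibility there is a Galois representation over $\mathbb T_{\mathfrak m}$. It gives a map $R\to\mathbb T_{\mathfrak m}$, where $R$ is the completed tensor product of the potentially crystalline lifting rings above $\ell$. The ring $R[1/\ell]$ is regular. By Theorem 2.1 and Galois invariance, liftability is constant on the points above each of its connected components. So $e_v$ is the image of an idempotent of $R[1/\ell]$.

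As $v$ and $\mathfrak m$ vary, these rings $R$ are versal rings of one flat $\ell$-adic formal algebraic stack of finite type [16, Proposition 4.8.10, Theorem 4.8.12]. Choose a smooth cover of this stack by $\mathrm{Spf}\,B$, with $B$ topologically of finite type. The ring $B$ is reduced and excellent. So its integral closure in $B[1/\ell]$ is finite over $B$, hence contained in $\ell^{-c}B$ for some $c$.

The formation of this integral closure commutes with completion and with formally smooth extension. Idempotents are integral. Thus $\ell^c$ times any idempotent of $R[1/\ell]$ lies in $R$, and we take $c_\ell=c$. ∎

## 5. In which a sparse projector is shown to be trivial

We write $\|\cdot\|$ for the Hilbert–Schmidt norm. All constants in this section are independent of $v$.

**Proposition 5.1.** *Let $e$ denote either $e_v$ or $e_v^0$. Then $\|e-e_\tau\|^2/\dim M_v\to0$ as $v\to\infty$.*

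This contradicts $e_v+e_v^0=e_\tau$, so it proves Theorem 3.1. It is enough to prove the convergence along a subsequence of any given sequence of places $v$.

Let $R\subset Y\times Y$ be the support of $e$. Since $e$ is an orthogonal projector, $\sum_\eta\|e(\xi,\eta)\|^2\le\dim V$ for each $\xi$. By Proposition 4.1, each row and each column of $R$ has at most $B$ elements, for a constant $B$.

Let $w$ be a split place of large norm. Let $T_w$ be the Hecke operator of $\mathrm{diag}(\varpi_w,1,\dots,1)$, of degree $d_w$. It makes $Y$ into a directed graph, with $d_w$ edges entering and leaving each vertex, and
$$(T_wf)(\xi)=\sum_{\epsilon:\xi\to\xi'}t_\epsilon f(\xi').$$
Here $t_\epsilon$ is unitary and is a scalar multiple of $V(\gamma_\epsilon)$. The element $\gamma_\epsilon\in\bar G(F^+)$ depends only on the image of the edge in $X$.

We use the spectral gap of [13]. On the orthogonal complement of the $G^1(\mathbb A)$-invariant functions in $L^2(\bar G(F^+)\backslash\bar G(\mathbb A))$, the norm of $T_w$ is $o(d_w)$ as $w\to\infty$, uniformly in the level. In particular, the elements $\gamma_\epsilon$ attached to the edges leaving a given point become equidistributed in $\bar G(F^+\otimes\mathbb R)$.

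From now on $v$ is always large in terms of $w$.

**Lemma 5.2.** *Given two vertices of $Y$, possibly equal, the number of pairs of distinct edges that leave them and have a common endpoint is bounded in terms of $n$. The same holds with the directions reversed.*

*Proof.* Two distinct lattices have at most one common sublattice of colength one. So such a pair is determined by $\gamma=\gamma_{\epsilon_1}\gamma_{\epsilon_2}^{-1}$.

These elements $\gamma$ lie in a finite set independent of $v$, and they all carry one given flag over $k_v$ to another. Their ratios therefore fix a flag modulo $v$. For large $v$ they fix a flag in characteristic zero, and so they lie in a torus, because $\bar G$ is definite.

An element of the group they generate is determined by the $w$-adic valuations of its roots. Indeed, if these all vanish then the element has finite order, and $U$ is neat. For our ratios, the valuations lie in a subset of $\frac1{n!}\mathbb Z$ bounded in terms of $n$. The reversed statement has the same proof. ∎

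The identity $T_we=eT_w$ says that, for all $\xi$ and $\eta'$,
$$\sum_{\epsilon:\xi\to\xi'}t_\epsilon\,e(\xi',\eta')=\sum_{\epsilon':\eta\to\eta'}e(\xi,\eta)\,t_{\epsilon'}.$$
As $(\xi,\eta')$ varies, each side has $d_w|R|$ nonzero terms in all. Call a nonzero term *isolated* if it is the only one on its side for its pair $(\xi,\eta')$. By Lemma 5.2, only $O(|R|)$ terms fail to be isolated.

Every isolated term on the right must face a nonzero term on the left. Hence there are at least $(d_w-C)|R|$ equations, with $C$ independent of $w$, of the form
$$t_\epsilon\,e(\xi',\eta')=e(\xi,\eta)\,t_{\epsilon'}\tag{1}$$
in which both terms are isolated. We call these equations *squares*, and we say that (1) *starts at* $(\xi,\eta)$. At most $d_w$ squares start at any pair.

**Lemma 5.3.** *Suppose that $w$ is large enough and that at least $d_w/2$ squares start at $(\xi,\eta)$. Then $e(\xi,\eta)$ is a scalar multiple of $V(g)$ for some $g\in\bar G(F^+)$.*

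*Proof.* By Proposition 4.1, it suffices to treat a fixed matrix $A=e(\xi,\eta)$ that satisfies the hypothesis for infinitely many $w$. Put $\mathbf G=\mathrm{Res}_{F^+/\mathbb Q}\bar G$, a $\mathbb Q$-simple group. Let $\mathbf H\subset\mathbf G\times\mathbf G$ be the Zariski closure of the group of rational pairs $(a,b)$ such that $V(a)A$ is proportional to $AV(b)$.

By the pigeonhole principle, a positive proportion of our squares have the same value of $e(\xi',\eta')$. For two such squares, (1) shows that
$$(\gamma_{\epsilon_1}\gamma_{\epsilon_2}^{-1},\ \gamma_{\epsilon_1'}\gamma_{\epsilon_2'}^{-1})\in\mathbf H(\mathbb Q).$$
Each edge $\epsilon'$ occurs in at most one of our squares, and each edge $\epsilon$ in at most $B$ of them. So a single coset of either projection of $\mathbf H$ contains a positive proportion of the Hecke elements. By equidistribution, both projections of $\mathbf H$ are all of $\mathbf G$.

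The kernel of each projection is a normal $\mathbb Q$-subgroup of $\mathbf G$. It is not $\mathbf G$, because $V$ is irreducible of dimension greater than one. Therefore $\mathbf H$ is the graph of a $\mathbb Q$-automorphism of $\mathbf G$, and $A$ intertwines $V$ projectively with its twist by this automorphism.

By the choice of $\lambda$, the automorphism is inner. Since $\mathbf G$ is adjoint, it is given by a rational element, and Schur's lemma finishes the proof. ∎

*Proof of Proposition 5.1.* Let $R_0\subset R$ be the set of pairs whose entry is proportional to some $V(g)$ with $g$ rational. The element $g$ is then unique, and it lies in a fixed finite set. By Lemma 5.3, $|R\smallsetminus R_0|\le2C|R|/d_w$.

If $\xi$ and $\eta$ lie above $x,y\in X$, then $x^{-1}gy$ lies in one of finitely many double cosets $UhU\subset\mathcal G$. We may assume that the elements $h$ are trivial at $v$ and $w$. The triples $(x,y,g)$ belonging to $h$ are the points of
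$$X_h=\bar G(F^+)\backslash\mathcal G/(U\cap hUh^{-1}).$$

Collect the entries of $e$ that belong to $(x,y,g)$. They form an operator
$$V(g)\otimes\tilde e(x,y,g)\,I_v(g),\qquad\tilde e(x,y,g)\in\mathrm{End}(I_v).$$
In this way the restriction of $e$ to $R_0$ becomes an automorphic form $\tilde e$ on $\coprod_hX_h$, with coefficients in $\mathrm{End}(I_v)$. The constant form $\mathrm{Id}$ on $X_h$ corresponds to the Hecke operator $[UhU]$.

To define $[UhU]$ and to normalize the scalars, we extend $\omega$ to the centre of the unitary similitude group and lift $h$ to that group. Let $\mathcal H$ be the resulting Hecke algebra of $(\mathcal G,U)$. Each of its elements acts on $M_v$ for all large $v$.

Consider a square that starts in $R_0$. By (1), it ends at a pair of $R_0$ whose element is $g'=\gamma_\epsilon^{-1}g\gamma_{\epsilon'}$. Both $g$ and $g'$ are integral at $w$. So $(\epsilon,\epsilon')$ is an edge of the Hecke graph of $X_h$, and (1) says that the corresponding entry of $\tilde e$ is parallel along this edge. All but $O(|R|)$ of the edges leaving the support of $\tilde e$ arise in this way. Hence
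$$\mathrm{Re}\,\langle T_w\tilde e,\tilde e\rangle\ge(d_w-C')\,\|\tilde e\|^2,\tag{2}$$
with $C'$ independent of $w$.

The representation $I_v$ is irreducible under $\mathrm{SL}_n(k_v)$, because the $\theta_i$ are distinct and have order prime to $n!$. So the $G^1(\mathbb A)$-invariant forms on $X_h$ are spanned by the forms $\chi\cdot\mathrm{Id}$. Here $\chi$ runs through a fixed finite group of characters of $\mathcal G$.

On $\chi\cdot\mathrm{Id}$, the operator $T_w$ acts by $\chi(\varpi_w)d_w$. If $\chi\neq1$, there are arbitrarily large split places $w$ with $\chi(\varpi_w)\ne1$. Apply (2) and the spectral gap to finitely many such places. We find constants $c_h=c_h(v)$ such that
$$\|\tilde e-(c_h\mathrm{Id})_h\|=o(\|\tilde e\|)\qquad(v\to\infty).$$

The nonzero entries of $\tilde e$ are bounded below, so $\max_h|c_h|$ is bounded below. It is bounded above because $\|e\|^2\le\dim M_v$. After passing to a subsequence, we obtain a nonzero element $f\in\mathcal H$ with
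$$\|e-f\|^2=o(\dim M_v).$$

For fixed $\gamma\ne1$, the quotient $\mathrm{tr}\,I_v(\gamma)/\dim I_v$ tends to zero. So a nonzero element of $\mathcal H$ has squared norm $\gg\dim M_v$ on $M_v$. The identities satisfied by $e$ therefore pass to $f$: we have $f^2=f=e_\tau f$, and $f$ commutes with $\prod_{u\in\Sigma}\mathrm{GL}_n(k_u)$.

Thus $f$ is an idempotent in a tensor product of local Hecke algebras with fixed central character. These algebras are:

- the spherical algebra, outside $\Sigma$;
- $\mathbb C$, at a supercuspidal place;
- the spherical algebra of $\mathrm{GL}_1\times\mathrm{GL}_{n-1}$, at a reflection place.

Each of them is the ring of functions on a quotient of a coset of a complex torus. So their tensor product is a domain, and $f=e_\tau$. ∎

## 6. In which some Selmer groups are killed by twisting

We now look for one liftable form. Let $\pi$ be as in Theorem 1.1. Let $\mathcal B$ be the finite set consisting of the roots of $\mathrm{GL}_n$ and the nonzero differences of weights of $r$.

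For a simple root $\alpha$, an *$\alpha$-string* is a maximal set of weights of $r$ that are congruent modulo $\mathbb Z\alpha$. Since weights have multiplicity one, each string carries an irreducible representation of the corresponding $\mathrm{SL}_2$. A vector $h\in\mathbb Z^n$ is *adapted to $\alpha$* if every $\alpha$-string is an interval for the order defined by $\mu\mapsto\langle h,\mu\rangle$. This happens when $\langle h,\alpha\rangle$ is small compared with the gaps between different strings.

Over a base change $E$ of $F$, choose algebraic characters $\chi_1,\dots,\chi_n$ with $\chi_i\chi_i^c=\varepsilon^{1-n}$ and $\prod_i\chi_i=\det\rho_\pi$. At one embedding above each complex place, we are free to prescribe the vector $h$ of Hodge–Tate weights, subject only to its sum. We require:

- all these vectors are dominant, and $|\langle h,\beta\rangle|\ge2$ for $\beta\in\mathcal B$;
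- for each simple root $\alpha$, there are $N$ places reserved for $\alpha$ at which $h$ is adapted to $\alpha$.

After a further base change, the Hecke characters attached to the $\chi_i$ are everywhere unramified, and so is $E/E^+$. We end with one more quadratic base change, so that the real places of $E^+$ come in pairs with the same $h$.

Put $d=[E^+:\mathbb Q]$. Let $p$ be a large prime that splits completely in $E$ and in the field of coefficients. The $d$ places of $E^+$ above $p$ correspond to the real places. For a weight $\mu$, write $\chi^\mu=\prod_i\chi_i^{\mu_i}$.

Let $\beta\in\mathcal B$. At each place $w\mid p$ of $E$, the group $H^1(E_w,\chi^\beta)$ is a line. It is crystalline at exactly one of $w$ and $w^c$.

For distinct places $a,b\mid p$ of $E^+$, let $\mathrm{Sel}_{a,b}(\beta)\subset H^1(E,\chi^\beta)$ consist of the classes that are unrestricted above $a$, trivial above $b$, crystalline at the other places above $p$, and unramified outside $p$. Let $\mathrm{Sel}_{a,a}(\beta)$ be the Bloch–Kato Selmer group.

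**Lemma 6.1.** *We can twist the $\chi_i$ by characters of order dividing $p$, ramified only at split places prime to $p$, so that $\mathrm{Sel}_{a,b}(\beta)=0$ for all $a$, $b$ and $\beta$. The twist preserves the polarization and the product of the $\chi_i$.*

*Proof.* Put $\psi=\bar\chi^\beta$. Each triple $(a,b,\beta)$ defines a Selmer group for $\psi$ modulo $p$. Its local condition is the full cohomology at $d$ places above $p$ and zero at the other $d$. By the Greenberg–Wiles formula, this group has the same dimension as its dual Selmer group.

We shall modify these Selmer structures at a set $Q$ of split places $u$ with $\mathrm Nu\equiv1\pmod p$. For each $u\in Q$ we choose a ramified line $L_u\subset\mathrm{Hom}(G_u,\mathbb F_p)$, and we transport it to $u^c$. If $\psi(\mathrm{Frob}_u)=1$, this line replaces the unramified condition at $u$ and at $u^c$. Otherwise the local cohomology is zero. The equality of dimensions persists.

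Suppose that one of the modified groups is nonzero. The four characters $\psi^{\pm1}$ and $\psi^{\pm1}\bar\varepsilon$ are distinct. So Chebotarev's theorem gives a new place $u$, split in $E(\psi,\zeta_p)$, such that the Selmer group and its dual both localize nontrivially at $u$ and trivially at $u^c$.

By duality, relaxing the conditions at $u$ and $u^c$ adds just one class. It can be chosen trivial at $u$, and it is ramified at $u^c$. So, for all but one of the $p$ ramified lines $L_u$, the dimension of this Selmer group drops by one.

Each of the other Selmer groups is the kernel of a matrix with two rows, depending linearly on $L_u\in\mathbb P^1$. Its dimension exceeds the old one for at most two choices of $L_u$. Since $p$ is large compared with $d^2|\mathcal B|$, we can lower the total dimension. By induction, we can make all the groups vanish.

There is an element $g\in G_{E(\zeta_p)}$ with $\bar\chi^\beta(g)\ne1$ for all $\beta\in\mathcal B$. One may take a quotient of generators of tame inertia at two conjugate places above $p$. By Chebotarev's theorem, finitely many split places $Q'$ with this Frobenius in $E(\bar\chi_1,\dots,\bar\chi_n,\zeta_p)$ detect any given finite subgroup of $H^1(E,\mu_p)$.

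Poitou–Tate duality then gives a character $\eta:G_E\to\mu_p$ with $\eta^c=\eta^{-1}$. It is unramified outside $Q\cup Q'$ and their conjugates, and it spans $L_u$ at each $u\in Q$. Replace $\chi_i$ by $\chi_i\eta^{s_i}$, where $\sum_is_i=0$ and $\langle s,\beta\rangle\not\equiv0\pmod p$ for all $\beta\in\mathcal B$.

Take a primitive integral class in one of the groups $\mathrm{Sel}_{a,b}(\beta)$ for the new characters. Its reduction is nonzero. At $Q'$ the local cohomology of $\psi$ vanishes. At $u\in Q$ with $\psi(\mathrm{Frob}_u)=1$, the integral local cohomology is generated by the cocycle $(\chi^\beta-1)/(\zeta_p-1)$, whose reduction spans $L_u$. So the reduction lies in one of the Selmer groups that we have just killed, a contradiction. ∎

## 7. In which one liftable form is found on an eigenvariety

**Theorem 7.1.** *Over $E$ there is a liftable $r$-regular form with large monodromy and with the same central character as the base change of $\pi$.*

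Put $\rho_0=\bigoplus_i\chi_i$ and $\sigma_0=r\circ\rho_0=\bigoplus_\mu\chi^\mu$. In each of these sums the characters are residually distinct.

**The two eigenvarieties.** Both $\rho_0$ and $\sigma_0$ are automorphic for definite unitary groups over $E^+$, with hyperspecial level at $p$. This follows from the multiplicity formula for generic parameters ([28], [20, Theorem 1.7.1]). At finite places we take the generic members of the packets, which contribute the trivial character of the component group. The real places contribute equal characters in pairs, so the product is trivial.

Let $m$ be $n$ or $N$. Let $\mathfrak X_m$ be the generic fibre of the polarized deformation ring of $\bar\rho_0$ or $\bar\sigma_0$, unramified outside a fixed finite set. Let $Z_m$ be the space of pairs $(\sigma,\delta)$ such that $\sigma\in\mathfrak X_m$ and $(\sigma|_{G_v},\delta_v)$ lies on the trianguline variety for each $v\mid p$.

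The eigenvariety of the definite unitary group is equidimensional of dimension $md$. Its crystalline classical points of small slope are dense, and they accumulate at each classical point (see [5], [6], [10]). The space $\mathfrak X_m$ is finite over the pseudodeformation space, and its fibres are orbits of a group of signs [33, Proposition 3.29].

Pull the eigenvariety back to $\mathfrak X_m$, and keep the components that dominate components of the eigenvariety. This gives a closed reduced subspace $\mathcal E_m\subset Z_m$, equidimensional of dimension $md$. It contains $\rho_0$, respectively $\sigma_0$, with every refinement.

**The local model.** A refinement at $v$ of our sum of characters is an ordering of its summands. We describe it as a permutation of the ordinary ordering. Frobenius eigenvalues have ratios different from $1$ and $p$, so the results of [7, Sections 2.3 and 3.7] apply.

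The completed trianguline variety is a closed subspace of the local deformation space. It maps to the variety $X_m$ of triples $(\mathcal D,\mathrm{Fil},\nu)$. Here $\mathcal D$ is the flag on $D_{\mathrm{pdR}}$ given by the triangulation, $\mathrm{Fil}$ is the Hodge flag, and $\nu$ is Fontaine's operator, which preserves both. The variety $X_m$ is the closure of the locus where the two flags are opposite. It is normal of dimension $m^2$.

A tangent vector has one component for each pair $\{\mu,\mu'\}$ of summands, and one diagonal component. The component of a pair has a crystalline part, which moves $\mathrm{Fil}$ relative to the Frobenius eigenlines. Its other part is detected by an off-diagonal entry of $\nu$. The diagonal entries of $\nu$ are the derivatives of the weights. We obtain two constraints.

(T1) If the refinement does not invert $\{\mu,\mu'\}$, the component of this pair is crystalline. Otherwise $\nu$ would not preserve $\mathcal D$.

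(T2) The vector of derivatives of the weights is fixed by the permutation. Indeed, on $X_m$ the eigenvalues of $\nu$ along the two flags agree, in opposite orders.

Globally, the component of $\{\mu,\mu'\}$ lies in $H^1(E,\chi^{\mu-\mu'})$. It is automatically unramified away from $p$, by purity. The diagonal components are anticyclotomic homomorphisms $G_E\to\overline{\mathbb Q}_p$, and they correspond bijectively to the $md$ derivatives of the weights.

For each simple root $\alpha$, name the places reserved for $\alpha$ as $v_\alpha,v_{\alpha,1},\dots,v_{\alpha,N-1}$. Put $\mathcal A=\{v_\alpha\}_\alpha$.

**The family in rank $n$.** Refine $\rho_0$ by the reflection $s_\alpha$ at $v_\alpha$, and by the ordinary ordering at all other places. By (T2), the diagonal part of the tangent space of $Z_n$ has dimension at most $nd-(n-1)$.

By (T1) and the vanishing of the Bloch–Kato groups, only the simple roots contribute off the diagonal. Each contributes at most one class $c_\alpha$, crystalline away from $v_\alpha$. Since $\dim\mathcal E_n=nd$, all these bounds are attained. So $Z_n=\mathcal E_n$ near $\rho_0$, and this space is smooth there.

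Let $\mathcal Z\subset\mathcal E_n$ be a small neighbourhood of $\rho_0$ in the locus where the weights outside $\mathcal A$ are constant. It is smooth, and its tangent space contains the classes $c_\alpha$. Outside $\mathcal A$, its points are ordinary and crystalline.

The class $c_\alpha$ is nonzero at $v_{\alpha,i}$, because $\mathrm{Sel}_{v_\alpha,v_{\alpha,i}}(\alpha)=0$. Hence, on a dense Zariski open subset of $\mathcal Z$, the two-dimensional subquotient at $v_{\alpha,i}$ corresponding to $\alpha$ is non-split, for all $\alpha$ and $i$.

Call a point of this open subset *good* if its weights at $\mathcal A$ satisfy the following conditions.

- They are algebraic, and congruent to the original ones modulo $n$.
- They order the weights of $r$ in the original way, with very large gaps.
- They avoid a finite set of hyperplanes, to be specified below.

Good points are Zariski dense and accumulate at $\rho_0$. They have small slope, so they are classical and crystalline.

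**The germ in rank $N$.** Refine $\sigma_0$ as follows.

- At $v_\alpha$, reverse every $\alpha$-string.
- At $v_{\alpha,i}$, move the $i$-th element of each $\alpha$-string of length greater than $i$ to the end of its string.
- At the remaining places, use the ordinary ordering.

The pair formed by the $i$-th element of an $\alpha$-string and a later element is thus inverted at exactly two places, $v_\alpha$ and $v_{\alpha,i}$. No other pair is ever inverted.

**Proposition 7.2.** *The spaces $\mathcal E_N$ and $Z_N$ coincide in a neighbourhood of this refinement of $\sigma_0$.*

*Proof.* At $v_\alpha$ the strings are intervals. So the coarsenings of $\mathcal D$ and $\mathrm{Fil}$ by strings are opposite. They split $D_{\mathrm{pdR}}$, together with its deformations, into $\nu$-stable blocks indexed by the strings. At our point, the two flags coincide on each block.

Let $\widehat Z$ be the completion of $Z_N$, with the extra data of a global framing and of a basis of each block. We obtain a map
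$$\widehat Z\longrightarrow\widehat Y=\prod_s\widehat X_{m_s}.$$
Here $s$ runs over the $\alpha$-strings, for all $\alpha$, and $m_s$ is the length of $s$. The ring of $\widehat Y$ is a normal domain of dimension $\sum_sm_s^2$. Note that $\sum_sm_s=N|\mathcal A|$.

We bound the tangent space of the fibre of this map. The framing contributes $N^2$. The bases that keep both flags constant contribute at most $\sum_sm_s(m_s+1)/2$.

In the fibre, all derivatives of weights at $\mathcal A$ vanish. By (T2), the places $v_{\alpha,i}$ impose $m_s(m_s-1)/2$ further conditions for each string $s$. So the diagonal contributes at most
$$Nd-N|\mathcal A|-\sum_sm_s(m_s-1)/2 .$$

A pair that lies in no string contributes a Bloch–Kato class, which is zero. Consider a pair in an $\alpha$-string whose first member is the $i$-th element. Its component is trivial at $v_\alpha$, because in the fibre both $\nu$ and the relative position of the flags are constant on the block. By (T1), the component lies in $\mathrm{Sel}_{v_{\alpha,i},v_\alpha}(\mu-\mu')$, which is zero.

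The total is at most $N^2+Nd$. So the ring of $\widehat Z$ is a quotient of a power series ring in $N^2+Nd$ variables over the ring of $\widehat Y$. This power series ring is a domain of dimension $N^2+Nd+\sum_sm_s^2$.

The completion of $\mathcal E_N$, with the same extra data, is closed in $\widehat Z$ and has this same dimension. The three rings are therefore equal. ∎

*Proof of Theorem 7.1.* Applying $r$ to the representations in $\mathcal Z$ gives a family in $\mathfrak X_N$ through $\sigma_0$. We equip it with parameters as follows. At $v_\alpha$ we use the characters $\delta^\mu$, listed in the original Hodge–Tate order. At $\rho_0$ this reverses the Frobenius eigenvalues in each $\alpha$-string, as required. At the other places the family is crystalline of constant weight, and we continue the chosen refinements of $\sigma_0$.

At a good point all these refinements are non-critical. At $v_\alpha$ this holds because the slopes are constant and the gaps are large. At the ordinary places it is clear.

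At $v_{\alpha,i}$, the Hodge flag is block triangular with respect to the strings, so the question concerns one string at a time. There we have a symmetric power of a non-split two-dimensional representation. View it as a space of polynomials in one variable. The Frobenius eigenvectors are the monomials, and the Hodge flag is given by the order of vanishing at a nonzero point. A nonzero polynomial with at most $j$ monomials has no nonzero root of multiplicity $j$ or more. So every ordering of the monomials is non-critical.

Good points therefore map into $Z_N$. By density, so does all of $\mathcal Z$. By Proposition 7.2, a good point $\rho$ close to $\rho_0$ maps into $\mathcal E_N$. A crystalline point of the eigenvariety with dominant weight and generic non-critical refinements is classical ([10, Proposition 4.2]; see the introduction of [7]). Hence $r\circ\rho$ is automorphic.

We next show that $\rho$ has large monodromy. For $\alpha=e_i-e_{i+1}$, the slopes show that $\rho|_{G_{v_\alpha}}$ has an irreducible two-dimensional subquotient, with residual constituents $\bar\chi_i$ and $\bar\chi_{i+1}$. This holds for all $i$, and the $\bar\chi_i$ are distinct on inertia. So $\rho$ is irreducible.

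Suppose that $\rho$ were induced from a proper extension. That extension would be unramified at $p$, since $\rho$ is crystalline. The conjugates of the inducing representation would all have the same residual constituents, because $\bar\rho$ is a sum of characters of $G_E$. This contradicts the fact that the $\bar\chi_i$ are distinct on inertia at $p$.

As its Hodge–Tate weights are distinct, $\rho$ is therefore irreducible on the identity component of its monodromy group. This group contains the Hodge–Tate cocharacters. Up to conjugacy, $\mathrm{SL}_n$ has only finitely many proper connected irreducible subgroups. Each has rank less than $n-1$, and so imposes a linear relation on the weights. These are the hyperplanes that good points avoid. Thus the monodromy group contains $\mathrm{SL}_n$.

In particular $\rho$ and $r\circ\rho$ are irreducible, so $\rho$ comes from a liftable form. Finally, the character $\det\rho/\det\rho_\pi$ is residually trivial, and its Hodge–Tate weights are divisible by $n$. Its residually trivial $n$-th root is algebraic and conjugate self-dual. Twisting by the inverse of this root gives the required central character. ∎

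## 8. Completing the proof

Let $\pi$ and $r$ be as in Theorem 1.1. The case $N=1$ is trivial, so suppose that $N>1$.

Theorem 7.1 gives a solvable CM extension $E/F$ and a liftable $r$-regular form over $E$, with large monodromy and the same central character as $\pi_E$. By Theorem 3.1, $\pi_E$ is liftable. Since $r\circ\rho_\pi$ remains irreducible on $G_E$, solvable descent shows that $\pi$ is liftable.

Let $r(\pi)$ be the unitary twist, by a power of the norm, of the resulting cuspidal representation. Local-global compatibility [8], applied to $\pi$ and to $r(\pi)$, identifies the local parameters at all finite places. At the infinite places they are determined by the Hodge–Tate weights. The assertion on $L(s,\pi,r)=L(s,r(\pi))$ then follows from the theory of Godement and Jacquet. ∎
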